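\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\git}{/\!\!/}
\newcommand{\sss}{\mathrm{sss}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sing}{Sing}
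\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\title{Purity of the branch locus and smoothness of good moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the good moduli space of a smooth Artin stack whose stabilizers act orthogonally on its tangent spaces. We prove that the singular locus of $X$ is the union of the components of the branch locus that have codimension at least two. Thus $X$ is smooth if and only if the branch locus is pure of codimension one. In particular, the invariants of a real representation of any compact Lie group form a polynomial ring if and only if every non-principal orbit lies in the boundary of the orbit space. The proof uses no classification.
\end{abstract}

\maketitle

\part{Main Results}

\section{Introduction}

We work over $\CC$. Let $p\colon\X\to X$ be the coarse space of a smooth Deligne--Mumford stack. Two classical theorems bear on the smoothness of $X$. By the Zariski--Nagata purity theorem, if $X$ is smooth then the branch locus of $p$ is pure of codimension one. By the Chevalley--Shephard--Todd theorem, $X$ is smooth exactly when all stabilizers are generated by pseudo-reflections.

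Neither theorem applies when $\X$ is an Artin stack and $p$ is a good moduli space. The local model is then $[V/G]\to V\git G$, for a representation $V$ of a reductive group $G$. One calls $V$ \emph{coregular} if $V\git G$ is smooth, and \emph{cofree} if in addition $V\to V\git G$ is flat. Edidin, Satriano and Whitehead \cite{ESW} proposed that a purity condition should still govern these properties. They call a stable representation of a connected group \emph{pure} if the image of its strictly semistable locus is pure of codimension one in $V\git G$. Using classification and computer calculation, they proved that a stable irreducible representation of a simple group is pure if and only if it is cofree. They also obtained a criterion for tori.

The equidimensional case has recently been settled. Liu \cite{Liu} and Xu \cite{Xu} proved that normal finite images of smooth varieties have quotient singularities. This implies Popov's conjecture that equidimensional representations of connected groups are cofree. However, $V\git G$ is often smooth when the quotient map is not equidimensional. There our knowledge of coregularity has come mainly from tables, such as those of Schwarz \cite{Sch78} for simple groups and Littelmann \cite{Lit} for irreducible representations.

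This paper shows that for a large class of stacks, the following condition is both necessary and sufficient for $X$ to be smooth:
\begin{equation}\tag{$\star$}\label{star}
\text{Every irreducible component of the branch locus has codimension one.}
\end{equation}
The stabilizers may be arbitrary reductive groups, connected or not, and their representations may be reducible.

Throughout, $\X$ is a smooth connected Artin stack of finite type with affine diagonal, and $p\colon\X\to X$ is a good moduli space. Each closed point $x\in X$ has a unique closed point of $\X$ over it. We write $G_x$ for its stabilizer, which is reductive, and $N_x$ for its tangent space, which is a representation of $G_x$.

\begin{definition}
A representation is \emph{orthogonal} if it carries an invariant non-degenerate symmetric bilinear form. The stack $\X$ is \emph{orthogonal} if every $N_x$ is an orthogonal representation of $G_x$.
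\end{definition}

The terminology is that of \cite{BDIKP}. Examples include $[V/G]$ for orthogonal $V$, the stacks of representations of symmetric quivers and of free groups, and the stacks of semistable vector bundles on a curve.

\begin{definition}\label{def:branch}
The \emph{branch locus} $B\subset X$ is the set of $x$ such that $G_x$ acts non-trivially on $N_x$. The \emph{branch divisor} $D$ is the union of the components of $B$ of codimension one. The \emph{strictly semistable locus} $X^{\sss}\subset B$ is the set of $x$ such that the identity component $G_x^0$ acts non-trivially on $N_x$.

For a representation $V$ of $G$, these terms refer to $[V/G]$. A \emph{reflection subgroup} of $G$ is the stabilizer of a vector with closed orbit whose Luna stratum has codimension one in $V\git G$.
\end{definition}

Thus $X\smallsetminus B$ is the largest open set over which $p$ is a gerbe, and for Deligne--Mumford stacks $B$ is the usual branch locus. The set $X^{\sss}$ is the locus considered in \cite{ESW}. By the subgroup generated by a family of subgroups we mean the smallest closed subgroup containing them.

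\begin{theorem}\label{thm:main}
Let $\X$ be orthogonal. Then $\Sing X$ is the union of the irreducible components of $B$ of codimension at least two. Moreover, the following are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $X$ is smooth.
\item Condition \eqref{star} holds, that is, $B=D$.
\item For every $x\in B$, the group $G_x$ is generated by its reflection subgroups for the representation $N_x$.
\end{enumerate}
\end{theorem}

Orthogonal representations are the complexifications of real representations of compact groups, so the theorem has a real form. Recall that the \emph{boundary} of an orbit space is the closure of the union of its orbit type strata of codimension one.

\begin{corollary}\label{cor:compact}
Let $V_\RR$ be a real representation of a compact Lie group $K$. Then $\RR[V_\RR]^K$ is a polynomial ring if and only if every non-principal orbit lies in the boundary of $V_\RR/K$.
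\end{corollary}

For finite $K$ this is the Chevalley--Shephard--Todd theorem for real groups, and our proof is different from the classical ones. The strictly semistable locus plays the following role.

\begin{theorem}\label{thm:sss}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $\X$ is orthogonal, then $X$ has finite quotient singularities if and only if $X^{\sss}\subset D$.
\item A non-trivial orthogonal representation of a connected reductive group is coregular if and only if it is pure in the sense of \cite{ESW}.
\end{enumerate}
\end{theorem}

These results come from a structure theorem which holds whether or not the quotient is smooth. It says that the branch divisor can be removed without changing the ring of invariants.

Let $V$ be an orthogonal representation of $G$, with quotient map $\pi\colon V\to V\git G$. Fix a maximal compact subgroup $K\subset G$ and a $K$-stable real form $V_\RR$ on which the bilinear form is positive definite. In Lemma \ref{lem:disc} we construct the \emph{discriminant} $F$. It is a homogeneous invariant, non-negative on $V_\RR$, whose zero set in $V\git G$ is $D$.

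\begin{theorem}\label{thm:slice}
Suppose that $D\neq\varnothing$, and let $m=\deg F$. Let $v_0$ be a point at which $F$ attains its maximum on the unit sphere of $V_\RR$. Let $H$ be the stabilizer of $v_0$, and let $W=(\fg v_0)^\perp$ be its slice representation.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Some automorphism of $V\git G$ carries $\pi(0)$ to $\pi(v_0)$.
\item The representation $W$ of $H$ has empty branch divisor, and there is an isomorphism of graded algebras
\[
\CC[V]^G\simeq\CC[W]^H .
\]
Here the linear forms on $W$ are graded by the eigenvalues of
\[
A=1-\tfrac1m\Hess(\log F)(v_0)|_W,
\]
which lie in $\frac12\ZZ_{>0}$.
\item We have $G=NH$, where $N$ is the normal subgroup generated by the reflection subgroups.
\item $V$ is coregular if and only if $H$ acts trivially on $W$. In that case the degrees of the basic invariants are the eigenvalues of $A$.
\end{enumerate}
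\end{theorem}

So coregularity is decided by the stabilizer of a single vector.

\begin{remark}[Relation to earlier work]
The implication from smoothness to purity is elementary. The substance of Theorem \ref{thm:main} is the converse, for which we know of no earlier classification-free result of this generality. Panyushev \cite{Pan} studied reflection groups and connected groups through the geometry of their orbit spaces. Orbit spaces with boundary were studied by Gorodski and Lytchak \cite{GL}, and for simple groups they were classified by Gorodski, Kollross and Wilking \cite{GKW}.

Several ingredients of our proof have precedents. The orbit of $v_0$ is an algebraic counterpart of the soul orbit of Grove--Searle \cite{GS} and Wilking \cite{Wil}. The divisibility in Lemma \ref{lem:tangent} comes from the tangency of invariant vector fields to strata \cite{Sch80}; for coregular groups it is the boundary equation of Sartori and Talamini \cite{ST}. For Coxeter groups, the gradient flow of $\log F$ is the freezing limit studied by Voit and Woerner \cite{VW}, and the relation between the Hessian and the degrees is known from Calogero--Moser systems \cite{CS}. In those settings the ring of invariants is known in advance to be polynomial. Here the flow is used to prove that it is.
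\end{remark}

\subsection{Questions and examples}

Orthogonality cannot be dropped from either direction of Theorem \ref{thm:main}.

\begin{example}
Let $\mu_4$ act on $\CC^2$ with weights $(1,2)$, as in \cite{ESW}. The branch locus is a curve, but the quotient has an $A_1$-singularity. In the other direction, the symplectic representation $(\CC^2)^{\oplus3}$ of $\mathrm{SL}_2$ has quotient $\CC^3$, and its branch locus is a point.
\end{example}

\begin{remark}[Flatness]
By Theorem \ref{thm:main} and miracle flatness, an orthogonal stack has $X$ smooth and $p$ flat if and only if \eqref{star} holds and the fibers of $p$ have constant dimension. The second condition does not follow from the first. For $\mathrm{SO}_4$ acting on three vectors, the quotient is $\CC^6$ and the general fiber has dimension $6$. The triples contained in an isotropic plane form a $7$-dimensional subset of the null cone.
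\end{remark}

Condition (3) of Theorem \ref{thm:main} involves all the stabilizers at once. We do not prove the corresponding statement at a single point.

\begin{question}
Let $V$ be an orthogonal representation of a possibly disconnected reductive group $G$, with trivial principal isotropy group. In Theorem \ref{thm:slice}, is $N\cap H$ trivial?
\end{question}

\begin{question}
Does Corollary \ref{cor:compact} hold for the algebra of basic polynomials of a singular Riemannian foliation of a sphere with closed leaves?
\end{question}

\section{Outline of the proofs of the main theorems}

\subsection{Theorem \ref{thm:slice}}
The vector field $\nabla\log F$ has poles on $V$. Nevertheless it induces a derivation $\eta$ of $\CC[V]^G$, because gradients of invariants are tangent to the branch divisor. This derivation lowers degrees by two. It is therefore locally nilpotent, and it integrates to an action of the additive group on $V\git G$. At $v_0$, the Lagrange multiplier rule says that $\eta$ is a multiple of the Euler field. So the flow follows the ray through $v_0$, and it reaches the vertex in finite time. This gives the automorphism (\S\ref{sec:flow}). Luna's slice theorem and a linearization argument then identify the two rings of invariants (\S\ref{sec:slice}).

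\subsection{Theorem \ref{thm:main}}
The point $\pi(v_0)$ does not lie on $D$. If $B=D$, it is a smooth point, and so the vertex is smooth too. Conversely, if $V\git G$ is an affine space, the real orbit space is a proper closed subset of $\RR^d$ with non-empty interior. Its frontier produces a branch divisor. Applying this to every slice representation gives the theorem (\S\ref{sec:main}).

\subsection{Theorem \ref{thm:sss}}
If $X^{\sss}\subset D$, then $H$ acts on $W$ through a finite group. For connected $G$ the smooth locus of $V\git G$ is simply connected, so quotient singularities cannot occur (\S\ref{sec:sss}).

\part{Orthogonal representations: proof of Theorem \ref{thm:slice}}

In this part, $V$ is an orthogonal representation of a reductive group $G$, with bilinear form $\langle\ ,\ \rangle$. We put
\[
R=\CC[V]^G=\bigoplus_{n\geq0}R_n,\qquad X=\operatorname{Spec}R,\qquad d=\dim X,
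\]
and let $R_+$ be the ideal of the vertex $\pi(0)$.

The image of $K$ lies in a maximal compact subgroup of $\mathrm O(V)$, so a real form $V_\RR$ as in the introduction exists. We have $R=\RR[V_\RR]^K\otimes\CC$. Every real vector has a closed $G$-orbit, and its stabilizer in $G$ is the complexification of its stabilizer in $K$ \cite[\S5]{Sch80}.

\section{Basic facts about orthogonal representations}

We use the following results of Luna \cite{Lun73,Lun75}; see also \cite[\S5]{Sch80}. Let $Gv$ be a closed orbit and $x=\pi(v)$, so that $G_x=G_v$ and $N_x=V/\fg v$.
\begin{enumerate}[label=(L\arabic*)]
\item \'Etale locally on the quotients, $[V/G]\to X$ near $x$ is isomorphic to $[N_x/G_x]\to N_x\git G_x$ near the vertex.
\item The points $y\in X$ with $G_y$ conjugate to $G_x$ form a stratum of dimension $\dim N_x^{G_x}$, with closure $\pi(V^{G_x})$. There are finitely many strata. The group of the open stratum is called the principal isotropy group, and it is conjugate to a subgroup of every $G_x$.
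\end{enumerate}

\begin{lemma}\label{lem:basic}
Every $N_x$ is orthogonal, and $B$ is the complement of the open stratum. Over $X\smallsetminus B$ the map $\pi$ is smooth and its fibers are single orbits. The sets $B$ and $X^{\sss}$ are closed and stable under scaling.
\end{lemma}

\begin{proof}
A representation is orthogonal if and only if it is self-dual and each symplectic irreducible representation occurs in it with even multiplicity. As representations of $G_v$, we have $V\oplus\fg_v\simeq N_x\oplus\fg$. Since $V$, $\fg$ and $\fg_v$ are orthogonal, so is $N_x$.

Write $N_x=N_x^{G_x}\oplus N'$. By (L2), $x$ lies in the open stratum if and only if $N'$ has no non-constant invariants. The quadratic form of $N'$ is such an invariant unless $N'=0$. This identifies $B$. The remaining assertions follow from (L1) and from the fact that scaling commutes with $G$.
\end{proof}

In particular, every irreducible component of $B$ contains the vertex.

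\begin{lemma}\label{lem:nocontract}
If $\Delta\subset V$ is a $G^0$-stable prime divisor, then $\pi(\Delta)$ is a divisor in $X$.
\end{lemma}

\begin{proof}
The map $V\git G^0\to X$ is finite, so we may assume that $G$ is connected. An equation $h$ of $\Delta$ is a semi-invariant with some character $\chi$. The conjugate polynomial $\bar h$ transforms under $K$ by $\bar\chi=\chi^{-1}$, so $h\bar h\in R$. The zero set of $h\bar h$ in $X$ is pure of codimension one, and it equals $\pi(\Delta)\cup\pi(\bar\Delta)$. These two closed sets are complex conjugate, so they have the same dimension.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $f\in\CC[V]$ be a reduced equation for the union of the prime divisors contained in $\pi^{-1}(B)$. After multiplying $f$ by a scalar, $f$ is real and homogeneous, and $F=f^2$ is an invariant whose zero set in $X$ is $D$. If $G$ is connected, then $f$ is itself invariant.
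\end{lemma}

\begin{proof}
The set $\pi^{-1}(B)$ is stable under $G$, scaling and complex conjugation. Hence $f$ is a homogeneous semi-invariant, and we may take it to be real. Then $K$ acts on $f$ by a real character, whose values are $\pm1$. So $f^2$ is invariant, and $f$ is invariant if $G$ is connected.

The zero set of $F$ in $X$ is pure of codimension one and lies in $B$, so it lies in $D$. Conversely, let $D_1$ be a component of $D$. Since $X$ is normal, there is an open set $U$ meeting $D_1$ in which $D_1$ is defined by one equation. Then $\pi^{-1}(D_1\cap U)$ is pure of codimension one, so $F$ vanishes on it. As $\pi$ is surjective, $F$ vanishes on $D_1$.
\end{proof}

For $g\in\CC[V]$, define the gradient $\nabla g\colon V\to V$ by $\langle\nabla g(v),w\rangle=dg_v(w)$. If $g\in R$, then $\nabla g$ is $G$-equivariant.

\begin{lemma}\label{lem:tangent}
Let $\Phi\in R$ be an invariant whose zero set in $X$ is contained in $B$. Then
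\[
\langle\nabla\Phi,\nabla g\rangle\in\Phi R\qquad\text{for all }g\in R.
\]
\end{lemma}

\begin{proof}
Let $\theta$ be the derivation $h\mapsto\langle\nabla h,\nabla g\rangle$ of $R$. Since $R$ is normal, it suffices to show that $\theta(\Phi)/\Phi\in R_\fp$ for every height one prime $\fp$ containing $\Phi$.

The divisor defined by $\fp$ is a component of $B$. By (L2), it is $\pi(V^S)$ for some subgroup $S$. Thus $\fp$ consists of the invariants that vanish on $V^S$. By equivariance, $\nabla g$ maps $V^S$ into $V^S$, so $\theta(\fp)\subset\fp$. Write $\Phi=ut^e$ in $R_\fp$, with $u$ a unit and $t$ a uniformizer. Then
\[
\frac{\theta(\Phi)}{\Phi}=\frac{\theta(u)}{u}+e\,\frac{\theta(t)}{t}\in R_\fp.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:easy}
Suppose that $G$ acts non-trivially on $V$ and that $X$ is smooth at the vertex. Then $D\neq\varnothing$. More precisely, the non-principal $K$-orbits form a subset of $V_\RR/K$ of dimension $d-1$.
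\end{lemma}

\begin{proof}
After splitting off $V^G$, we may assume that $V^G=0$ and $V\neq0$. The ring $R$ is graded and regular at $R_+$, so it is a polynomial ring. Choose real homogeneous generators $f_1,\dots,f_d$. There are no linear invariants, so we may take $f_1(v)=\langle v,v\rangle$.

The map $(f_1,\dots,f_d)\colon V_\RR\to\RR^d$ is proper. It identifies $V_\RR/K$ with a closed semi-algebraic subset $C$ of a half-space. If $v\in V_\RR$ and $\pi(v)\notin B$, then this map is a submersion at $v$, by Lemma \ref{lem:basic}. So $v$ maps to an interior point of $C$. Such vectors exist because $V_\RR$ is Zariski dense in $V$.

It follows that the frontier of $C$ is contained in $B$ and disconnects $\RR^d$. The frontier therefore has dimension $d-1$, and so does $B$. Finally, a real vector $v$ has a non-principal $K$-orbit exactly when its slice representation is non-trivial, that is, when $\pi(v)\in B$.
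\end{proof}

The argument for the next lemma is standard for semisimple groups; compare \cite{Pan}.

\begin{lemma}\label{lem:pi1}
If $G$ is connected and $X$ has finite quotient singularities, then $X$ is smooth.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:nocontract}, the complement of $V'=\pi^{-1}(X_{\reg})$ has codimension at least two. So $V'$ is simply connected. Over a dense Zariski open set $U\subset X_{\reg}$, the map $\pi$ is a fiber bundle with connected fibers. Hence
\[
\pi_1(\pi^{-1}(U))\to\pi_1(U)\to\pi_1(X_{\reg})
\]
is surjective. This composite factors through $\pi_1(V')$, so $X_{\reg}$ is simply connected.

Because $X$ is a cone, the smooth locus of its germ at the vertex is also simply connected. A quotient singularity with this property is smooth \cite{Pri}. Thus $X$ is smooth at the vertex, and hence everywhere.
\end{proof}

\section{Moving the vertex}\label{sec:flow}

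This section contains the key step. Let $E$ be the Euler derivation of $R$, which acts on $R_n$ as multiplication by $n$.

\begin{proposition}\label{prop:flow}
Let $\Phi\in R$ be homogeneous of degree $m>0$, and suppose that its zero set in $X$ is contained in $B$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The formula
\[
\eta(g)=\frac{\langle\nabla\Phi,\nabla g\rangle}{m\,\Phi}
\]
defines a locally nilpotent derivation of $R$. The automorphism $\varphi=\exp(-\eta/2)$ satisfies $\varphi E\varphi^{-1}=E-\eta$.
\item Suppose that $v\in V$ satisfies
\begin{equation}\label{eq:critical}
\Phi(v)\neq0\qquad\text{and}\qquad\nabla\Phi(v)=m\,\Phi(v)\,v .
\end{equation}
Then $\varphi(R_+)$ is the maximal ideal of $\pi(v)$. In particular, all solutions of \eqref{eq:critical} have the same image in $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:tangent}, $\eta$ is a derivation of $R$. It maps $R_n$ to $R_{n-2}$. Therefore it is locally nilpotent, and $[\eta,E]=2\eta$. Hence
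\[
\varphi E\varphi^{-1}=E-\tfrac12[\eta,E]=E-\eta .
\]

For (2), let $g\in R_n$ with $n>0$. By \eqref{eq:critical} and Euler's formula,
\[
\eta(g)(v)=\langle v,\nabla g(v)\rangle=n\,g(v).
\]
The same identity applies to each $\eta^j(g)\in R_{n-2j}$. By induction,
\begin{equation}\label{eq:iterate}
\eta^j(g)(v)=n(n-2)\cdots(n-2j+2)\,g(v)=2^j\,j!\binom{n/2}{j}g(v).
\end{equation}
If $n$ is even, this gives
\[
\varphi(g)(v)=\sum_{j=0}^{n/2}(-1)^j\binom{n/2}{j}g(v)=0.
\]
If $n$ is odd, the binomial coefficient in \eqref{eq:iterate} is never zero, while $\eta^j(g)=0$ for large $j$. So $g(v)=0$. Then \eqref{eq:iterate} vanishes for all $j$, and again $\varphi(g)(v)=0$.

Thus the maximal ideal $\varphi(R_+)$ vanishes at $\pi(v)$.
\end{proof}

\section{The slice at the maximum}\label{sec:slice}

We now prove Theorem \ref{thm:slice}. We use $\eta$ and $\varphi$ from Proposition \ref{prop:flow} with $\Phi=F$, and we put $x_0=\pi(v_0)$.

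\begin{proof}[Proof of Theorem \ref{thm:slice}\textup{(1)}]
The polynomial $F=f^2$ is non-negative and not identically zero on $V_\RR$, so $F(v_0)>0$. By the Lagrange multiplier rule, $\nabla F(v_0)=cv_0$ for some $c$. Pairing with $v_0$ gives $c=mF(v_0)$. Thus $v_0$ satisfies \eqref{eq:critical}, and Proposition \ref{prop:flow} shows that $\varphi(R_+)$ is the maximal ideal of $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slice}\textup{(2)}]
Since $v_0$ is real, its orbit is closed and $V=\fg v_0\oplus W$. Since $F(v_0)\neq0$, the point $x_0$ is not in $D$. By (L1), no component of the branch divisor of $W$ passes through the vertex of $W\git H$. So that divisor is empty.

Let $\cO=\CC[[W]]$, with maximal ideal $\fn$. By the slice theorem, restriction to $v_0+W$ identifies $\cO^H$ with the completion of $R$ at $x_0$. Put $\zeta=E-\eta$. By Proposition \ref{prop:flow} and part (1),
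\begin{equation}\label{eq:product}
\cO^H=\prod_{n\geq0}\varphi(R_n),\qquad\text{and $\zeta$ acts on $\varphi(R_n)$ as multiplication by $n$.}
\end{equation}
We will lift $\zeta$ to the slice and then linearize it.

The derivation $\zeta$ is induced by the $G$-equivariant vector field
\[
\xi(v)=v-\frac{\nabla F(v)}{m\,F(v)}
\]
on $\{F\neq0\}\subset V$. This field vanishes along $Gv_0$. Its derivative at $v_0$ is the real symmetric operator $1-\frac1m\Hess(\log F)(v_0)$. This operator kills $\fg v_0$, so it preserves $W$. Its restriction $A$ to $W$ is diagonalizable and commutes with $H$.

Choose an $H$-stable complement $\fm$ to $\Lie H$ in $\fg$. For $w\in W$ near $0$, we have $V=\fm(v_0+w)\oplus W$. Let $\xi_W(w)$ be the component of $\xi(v_0+w)$ in $W$. Then $\xi_W$ is an $H$-invariant vector field which vanishes at $0$ and has linear part $A$. The differentials of invariants vanish on $\fm(v_0+w)$. Therefore the derivation $\xi_W$ of $\cO$ restricts to $\zeta$ on $R$.

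The semisimple parts of $\xi_W$ on the finite-dimensional algebras $\cO/\fn^k$ are derivations, and they are compatible as $k$ varies. They define a derivation $\sigma$ of $\cO$ which commutes with $H$. By \eqref{eq:product}, $R$ is spanned by eigenvectors of $\xi_W$. So $\sigma=\zeta$ on $R$, and by continuity also on $\cO^H$.

Each surjection $\fn/\fn^{k+1}\to\fn/\fn^k$ has a section commuting with $H$ and $\sigma$, by complete reducibility. Hence so does $\fn\to\fn/\fn^2=W^*$. Such a section defines an $H$-equivariant formal change of coordinates on $W$. After making it, we may assume that $\sigma$ is the linear vector field $A$.

In these coordinates, $\CC[W]^H$ is spanned by eigenvectors of $\sigma$. So $\CC[W]^H\subset\bigoplus_n\varphi(R_n)=R$, by \eqref{eq:product}. Conversely, let $g\in\varphi(R_n)$. Since $\sigma$ is linear, each homogeneous term of the power series $g$ lies in the $n$-eigenspace of $\sigma$ on $\cO^H$. This eigenspace is the finite-dimensional space $\varphi(R_n)$. So only finitely many terms are non-zero, and $g\in\CC[W]^H$. Thus $\varphi$ gives an isomorphism $R\to\CC[W]^H$ which carries $R_n$ onto the $n$-eigenspace of $A$.

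Finally, let $\mu$ be an eigenvalue of $A$. The quadratic form of the $\mu$-eigenspace is a non-constant $H$-invariant of weight $2\mu$. So $2\mu$ is a positive integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slice}\textup{(3)}]
The closed normal subgroup $N$ is reductive, and $V$ is an orthogonal representation of $N$. Let $\pi_N\colon V\to V\git N$ be the quotient map, and let $B_N$ be its branch locus. If $Gv$ is closed, then the $N$-orbits in $Gv$ all have the same dimension, so they are closed as well.

We claim that the zero set of $F$ in $V\git N$ is contained in $B_N$. Let $\Delta\subset V$ be a component of $\{F=0\}$, and let $u\in\Delta$ be general. By Lemma \ref{lem:nocontract}, $\pi(u)$ is a general point of a component of $D$. Choose $v$ in the closed orbit over $\pi(u)$. Then $G_v$ is a reflection subgroup, so $G_v\subset N$.

The $G/N$-orbit of $\pi_N(v)$ is closed, and its stabilizer $G_vN/N$ is trivial. Since this closed orbit has the largest possible dimension, it is the whole fiber of $V\git N\to X$. After translating $v$, we may therefore assume that $\pi_N(u)=\pi_N(v)$. The group $N_v=G_v$ acts non-trivially on $V/\fg v$, which is a quotient of $V/(\Lie N)v$. So $\pi_N(u)\in B_N$. As $B_N$ is closed, the claim follows.

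We can now apply Proposition \ref{prop:flow} to the group $N$ and the invariant $F$. For every $g\in G$, the vector $gv_0$ satisfies \eqref{eq:critical}. Hence $\pi_N(gv_0)=\pi_N(v_0)$. Both vectors have closed $N$-orbits, so $gv_0\in Nv_0$. That is, $g\in NH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slice}\textup{(4)}]
If $H$ acts trivially on $W$, then $R\simeq\CC[W]$ by part (2), with generators in the stated degrees. Conversely, if $V$ is coregular then so is $W$. Since $W$ has empty branch divisor, $H$ acts trivially on it by Lemma \ref{lem:easy}.
\end{proof}

\part{Good moduli spaces}

By \cite[Theorem 4.12]{AHR} and Luna's slice theorem, $p\colon\X\to X$ near $x$ is isomorphic to $[N_x/G_x]\to N_x\git G_x$ near the vertex, \'etale locally on the moduli spaces. This identification preserves the stabilizers and tangent spaces at closed points. So it respects $B$, $D$ and $X^{\sss}$. We call $N_x\git G_x$ the \emph{local model} at $x$.

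\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B'$ be the union of the components of $B$ of codimension at least two.

Suppose that $x\notin B'$, and pass to the local model $V\git G$ at $x$. Every component of its branch locus contains the vertex, so $B=D$ in this model. If $D$ is empty, then $G$ acts trivially on $V$, and the model is smooth. Otherwise, the point $\pi(v_0)$ of Theorem \ref{thm:slice} lies outside $D=B$. This means that $H$ acts trivially on $W$, so the model is again smooth. Hence $\Sing X\subset B'$.

Now suppose that $x\in B\smallsetminus D$. Then $G_x$ acts non-trivially on $N_x$, and the local model has empty branch divisor. By Lemma \ref{lem:easy}, $X$ is singular at $x$. Since $B\smallsetminus D$ is dense in $B'$, we conclude that $\Sing X=B'$. In particular, (1) and (2) are equivalent.

Assume (1), let $x\in B$, and again pass to the local model $V\git G$. By Lemma \ref{lem:easy}, its branch divisor is non-empty. By Theorem \ref{thm:slice}(4), $H$ is a principal isotropy group. So $H$ is conjugate to a subgroup of a reflection subgroup, by (L2), and therefore $H\subset N$. Theorem \ref{thm:slice}(3) now gives $G=N$. This proves (3).

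Finally, assume (3), and let $x\in B$. The group $G_x$ is non-trivial, so it has at least one reflection subgroup. Thus the local model at $x$ has a non-empty branch divisor, and $x\in D$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
Let $V$ and $G$ be the complexifications of $V_\RR$ and $K$. We may assume that the action is non-trivial.

Suppose that every non-principal orbit lies in the boundary. The origin is such an orbit, so the boundary is non-empty. Each real stratum of codimension one maps into $B$, and the Zariski closure of its image has dimension $d-1$. So $D\neq\varnothing$, and $F$ vanishes on the boundary. The vector $v_0$ is therefore principal, and $V$ is coregular by Theorem \ref{thm:slice}(4).

Conversely, suppose that $V$ is coregular and that $v\in V_\RR$ is not principal. The slice representation at $v$ is non-trivial, and it is coregular by (L1). By Lemma \ref{lem:easy}, its real orbit space has a stratum of codimension one. This stratum is stable under positive scaling, so its closure contains the origin. Hence $Kv$ lies in the boundary.
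\end{proof}

\section{Proof of Theorem \ref{thm:sss}}\label{sec:sss}

We first compare Definition \ref{def:branch} with \cite{ESW}. By the slice theorem, the fiber of $\pi$ over $x$ is a single orbit if and only if the null cone of $N_x$ is $\{0\}$. This happens if and only if $G_x^0$ acts trivially on $N_x$. So $X^{\sss}$ is the image of the strictly semistable vectors in the sense of \cite{ESW}. Orthogonal representations are stable, by Lemma \ref{lem:basic}.

\begin{proof}[Proof of Theorem \ref{thm:sss}\textup{(1)}]
Suppose that $X^{\sss}\subset D$. The same inclusion holds in each local model $V\git G$, since both sides are cones. If $D$ is empty in this model, then $G^0$ acts trivially on $V$. Otherwise $\pi(v_0)\notin X^{\sss}$, so $H^0$ acts trivially on $W$, and $V\git G\simeq W\git H$. In both cases the model is the quotient of a vector space by a finite group.

Conversely, suppose that $X$ has finite quotient singularities and that there is a point $x\in X^{\sss}\smallsetminus D$. In the local model $V\git G$ at $x$, the branch locus has codimension at least two, and $G^0$ acts non-trivially on $V$.

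By (L1), the finite map $V\git G^0\to V\git G$ is \'etale over the complement of the branch locus. So it is \'etale in codimension one. Such a cover of a quotient singularity again has quotient singularities, since it corresponds locally to a subgroup of the local fundamental group. By Lemma \ref{lem:pi1}, $V\git G^0$ is smooth. By Lemma \ref{lem:easy}, it has a non-empty branch divisor.

The groups $G$ and $G^0$ have the same vectors with closed orbit, and the same normal spaces to those orbits. So the image of this divisor lies in the branch locus of $V\git G$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sss}\textup{(2)}]
If $V$ is pure, then $X^{\sss}\subset D$. By part (1) and Lemma \ref{lem:pi1}, $V$ is coregular.

Conversely, let $V$ be coregular. By Theorem \ref{thm:main} and Lemma \ref{lem:easy}, we have $X^{\sss}\subset B=D\neq\varnothing$. It remains to show that a general point $x$ of a component of $D$ lies in $X^{\sss}$.

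Suppose not, and let $v$ be a vector over $x$. Then $G_v$ acts on $N_x$ through a finite group. By (L2), its fixed space is a hyperplane $\{\ell=0\}$, where we take $\ell$ to be an eigenvector for $G_v$. The reduced polynomial $f$ of Lemma \ref{lem:disc} is invariant, because $G$ is connected. A slice at $v$ is transverse to the orbits, so the restriction of $f$ to it is reduced near $v$. This restriction is therefore a unit times $\ell$. Taking linear terms shows that $\ell$ is $G_v$-invariant. Then $G_v$ acts trivially on $N_x$, which contradicts $x\in B$.
\end{proof}

\section{Further results and examples}

\subsection{The general singular points}

Theorem \ref{thm:main} shows that the singular locus is generically of one of four types, whatever the stabilizers are. Let $M_k$ denote the variety of $k\times k$ matrices of rank at most one.

\begin{corollary}
Let $\X$ be orthogonal, and let $x$ be a general point of an irreducible component of $\Sing X$. Then near $x$, the space $X$ is \'etale locally the product of an affine space with one of the following:
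\begin{enumerate}[label=\textup{(\alph*)}]
\item $\CC^n/\Gamma$, where $n\geq2$ and $\Gamma\subset\mathrm O(n)$ is a non-trivial finite group acting freely on the unit sphere;
\item $M_k$, with $k\geq2$;
\item the quotient of $M_{2k}$ by an involution, with $k\geq1$;
\item the affine cone over the Grassmannian $\mathrm{Gr}(2,2k)$, with $k\geq2$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, $x$ is a general point of a component of $B$. So near $x$, the branch locus is the stratum through $x$. Write $N_x=N_x^{G_x}\oplus U$. Then the branch locus of $U$ is the vertex alone.

Let $L\subset G_x$ be a maximal compact subgroup, and let $U_\RR$ be an $L$-stable real form of $U$. Every non-zero vector of $U_\RR$ is principal. If $P\subset L$ is a principal isotropy group, it follows that $\Gamma=N_L(P)/P$ acts freely on the unit sphere of $U_\RR^P$. By the Luna--Richardson theorem \cite{LR},
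\[
U\git G_x\simeq U^P\git\Gamma_\CC .
\]

A compact Lie group that acts freely on a sphere is finite, or $\mathrm U(1)$, or the normalizer of $\mathrm U(1)$ in $\mathrm{Sp}(1)$, or $\mathrm{Sp}(1)$ \cite[Chapter III, \S8]{Bre}. In the last three cases, freeness forces the weights of $\mathrm U(1)$ to be $\pm1$. So $U_\RR^P$ is $\CC^k$, $\mathbb H^k$ or $\mathbb H^k$, respectively. The four cases give the quotients (a)--(d). The values excluded in the statement give smooth quotients.
\end{proof}

\subsection{Examples}

We end by showing how some classical results follow from the criteria.

\begin{example}[Real reflection groups]
A finite real reflection group acts simply transitively on its chambers. So every vector with non-trivial stabilizer lies on a mirror, and Corollary \ref{cor:compact} gives Chevalley's theorem \cite{Che} for these groups.
\end{example}

\begin{example}[Inner products]
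Let $\mathrm O_n$ act on $n\times n$ matrices by left multiplication. Then $F=\det^2$ and $m=2n$. By Hadamard's inequality we may take $v_0=n^{-1/2}I$. The stabilizer of $v_0$ is trivial, and $W$ is the space of symmetric matrices. The Hessian of $\log F$ at $v_0$ is the quadratic form $-2n\tr(w^2)$ on $W$, so $A=2$. By Theorem \ref{thm:slice}(4), the invariants form a polynomial ring on $n(n+1)/2$ quadratic generators.
\end{example}

\begin{example}[Binary sextics]
Let $\mathrm O(3)=\mathrm{SO}(3)\times\{\pm1\}$ act on the $7$-dimensional space of real harmonic cubics. Its elements of prime order are $-1$, the reflections, and rotations. The element $-1$ fixes only the zero vector. A cubic fixed by a rotation of prime order is a zonal harmonic plus a harmonic of a single angular frequency. So it is fixed by the reflection in some plane through the axis. Hence every cubic with non-trivial stabilizer is fixed by a reflection.

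The cubics fixed by a given reflection form a $4$-dimensional space, on which the centralizer has $1$-dimensional general orbits. So their image in the orbit space has dimension $3$. The orbit space therefore has dimension $4$, and all non-principal orbits lie in its boundary. Corollary \ref{cor:compact} now recovers Clebsch's theorem that the invariants of even degree of the binary sextic form a polynomial ring in four variables.
\end{example}

\begin{example}[Vector bundles]
Let $\X$ be the stack of semistable bundles of rank $r$ and fixed degree on a curve of genus $g\geq2$. The branch locus is the locus of strictly semistable bundles. Its components parametrize direct sums of two bundles of the same slope and of ranks $r_1+r_2=r$. Such a component has codimension $2r_1r_2(g-1)-1$, which equals one only when $g=r=2$. Theorem \ref{thm:main} thus gives the theorem of Narasimhan and Ramanan \cite{NR}: the moduli space is singular exactly at the strictly semistable points, except when $g=r=2$, in which case it is smooth.
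\end{example}

\end{document}
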